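# Universality of eigenvalues and eigenvector overlaps for interacting non-Hermitian random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study complex $N\times N$ random matrices whose entries may interact in an arbitrary way, provided that the matrix is generated by a diffusion with Lipschitz drift and isotropic noise of variance $1/N$. This includes densities $e^{-N\mathcal V}$ where $\mathcal V$ has bounded Hessian. We prove that at every bulk point the eigenvalues, the entire matrix of eigenvector overlaps and the microscopic pseudospectrum jointly have the same limit as for the Ginibre ensemble. No independence, invariance, convexity or weak coupling is assumed. For multi-matrix models with an arbitrary polynomial potential that have bounded norms and a large $N$ limit, we also show that the bulk carries the whole limiting eigenvalue distribution. The universal limit is the resolvent of an infinite pencil $D-w\Gamma$, built from the Bessel point process and an independent Gaussian array.

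## 1. Introduction

Local universality for Hermitian random matrices is known for two large families: matrices with independent entries, and matrix models with a density $e^{-N\operatorname{Tr}\mathsf V}$. For non-Hermitian matrices the second family is much less understood. The energy $\operatorname{Tr}\mathsf V(X,X^*)$ is not a function of the eigenvalues of $X$, so the eigenvectors cannot be integrated out, and in general the resolvent satisfies no closed Dyson equation. In this paper we prove bulk universality for such models, simultaneously for the eigenvalues and for the overlaps of the eigenvectors.

### 1.1. Eigenvalues and overlaps beyond independent entries

Let $\mu_i$ be simple eigenvalues of $X$, with bi-orthogonal right and left eigenvectors $\boldsymbol r_i,\boldsymbol l_i$ and spectral projections $P_i=\boldsymbol r_i\boldsymbol l_i^t$. The *overlaps* are

$$\mathcal O_{ij}=\langle \boldsymbol r_j,\boldsymbol r_i\rangle\langle \boldsymbol l_j,\boldsymbol l_i\rangle=\operatorname{Tr}P_j^*P_i .$$

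For the Ginibre ensemble they were analysed by Chalker and Mehlig [5], Bourgade and Dubach [3] and Fyodorov [12]. Cipolloni, Erdős, Henheik and Schröder [6] proved the lower bound $\mathcal O_{ii}\ge N^{1-\epsilon}$ in the bulk for an i.i.d. matrix with an arbitrary bounded deformation. Their paper is our starting point.

Bulk universality of the eigenvalues of i.i.d. matrices was proved by Tao and Vu [24] under four moment matching. This condition was removed by Maltsev and Osman [20] for complex matrices and by Dubova and Yang [8] for the complex eigenvalues of real matrices. Osman [22] proved universality of the diagonal overlaps. These three works rest on exact formulas for matrices with an independent Gaussian component. Gaussian block band matrices are studied in [17].

Without independence, the known results concern the eigenvalue density on scales above the spacing. Examples are the single ring theorem [13] and the inhomogeneous circular law for correlated entries [1]. For Hermitian multi-matrix models, Figalli and Guionnet [10] proved universality at weak coupling.

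Our main result, Theorem 2.5, shows that smoothness of the law is enough. At each bulk point, all overlaps $\mathcal O_{ij}$ converge jointly with the eigenvalues. The model enters only through two scale factors: the density of the eigenvalues, and the density of the singular values at zero. Theorem 2.7 shows that for polynomial matrix models the bulk points form an open set carrying the whole limiting eigenvalue distribution.

### 1.2. From singular vectors to the entire resolvent

The central idea of [6] is to study the eigenvectors of $X$ through the singular vectors of $X-z$. We push this idea further: the singular value decomposition $X-z=U\Sigma V^*$ at a *single* point $z$ determines the whole microscopic picture around $z$. Indeed,

$$U^*(X-z-\zeta)V=\Sigma-\zeta\,U^*V .$$

We condition on all but the $N^{0.02}$ smallest singular values and their vectors. The remaining left and right singular vectors turn out to be independently Haar rotated, up to a vanishing error in total variation. Consequently the corresponding corner of $U^*V$ becomes Gaussian and independent of $\Sigma$. For $\zeta\sim N^{-1/2}$ the pencil above then converges to a universal pencil $D-w\Gamma$.

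Conditioning on the exterior points goes back to Bourgade, Erdős and Yau [4]. The reduction to the small singular values is a Grushin problem, see [23]. The normalised determinant of the limiting pencil is a non-Hermitian counterpart of the stochastic zeta function of [25].

### 1.3. Local laws without a Dyson equation

This argument needs estimates on products of resolvents at almost optimal scales. We obtain them by following the martingale $\mathbf E[X\mid\mathcal F_t]$. Whatever the drift, the covariance of this martingale is isotropic up to a relative error proportional to the remaining time. This suffices for the method of characteristics [7, 18, 27]. We add a feedback term that steers the random characteristic to a prescribed end point. Five scalar quantities then satisfy a stable system of equations.

To locate the bulk of a polynomial model, we prove that its large $N$ limit always contains a free circular component. This is a free version of the reverse heat flow of [9]. Its proof uses a perturbative expansion in the spirit of [14] and a transport map as in [16].

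### 1.4. Notations

We write $\langle A\rangle=N^{-1}\operatorname{Tr}A$, $\|A\|$ for the operator norm and $\|A\|_2=(\operatorname{Tr}A^*A)^{1/2}$. Spaces of matrices are real Euclidean spaces with the norm $\|\cdot\|_2$. The upper left $k\times k$ corner of $A$ is $A_{[k]}$. Finite matrices are regarded as Hilbert–Schmidt operators on $\ell^2$ by padding with zeros. Constants $c,C>0$ do not depend on $N$. The abbreviation *w.h.p.* means with probability tending to one.

For a matrix $Y$ and $\eta>0$ we set

$$R=(Y^*Y+\eta^2)^{-1},\qquad \tilde R=(YY^*+\eta^2)^{-1},\qquad m_Y(\eta)=\eta\langle R\rangle,\qquad q_Y(\eta)=\eta^2\langle \tilde RR\rangle. \tag{1.1}$$

## 2. Main results

Let $W_t=(W^1_t,\dots,W^r_t)$ be $N\times N$ matrices whose entries are independent complex Brownian motions with $\mathbf E|(W^j_t)_{ab}|^2=t/N$. The number $r\ge1$ is arbitrary.

**Assumption 2.1.** The matrix $X$ is the first component of $Z_T$, where

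$$\mathrm dZ_t=b_t(Z_t)\,\mathrm dt+\mathrm dW_t,\qquad 0\le t\le T,$$

and $Z_0$ is independent of $W$. The drift is continuous, and continuously differentiable in $Z$ with $\|Db_t(Z)[E]\|_2\le L\|E\|_2$. The constants $T>0$ and $L\ge1$ do not depend on $N$. Moreover, $\langle X^*X\rangle\le C$ w.h.p.

**Example 2.2.** Let a tuple of matrices have a density proportional to $e^{-N\mathcal V}$, with $\mathcal V\in C^2$ and $\|\nabla^2\mathcal V\|\le 4L$. This law is stationary for $b=-\frac14\nabla\mathcal V$. Hence each matrix of the tuple satisfies Assumption 2.1 as soon as $\langle X^*X\rangle\le C$ w.h.p. Special cases are Gaussian matrices with any covariance operator bounded below by $c/N$, with no decay of correlations. The assumption also allows non-reversible dynamics started from a deterministic matrix.

The quantity $\frac2\pi m_{X-z}(\eta)$ is the density of singular values of $X-z$ at zero, smoothed on scale $\eta$. The quantity

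$$\tfrac1\pi q_{X-z}(\eta)=\tfrac1\pi\partial_z\partial_{\bar z}\big\langle\log(|X-z|^2+\eta^2)\big\rangle$$

is the regularised eigenvalue density. As in [6], we define the bulk through the singular values.

**Definition 2.3.** A point $z\in\mathbf C$ is in the *bulk* if there is $\kappa>0$ such that $m_{X-z}(\eta)\ge\kappa$ w.h.p. for every sufficiently small $\eta>0$ independent of $N$.

This is a condition on the global scale only. Our proof uses it at a single value of $\eta$, below a threshold that depends on $\kappa,L,T$.

### 2.1. The limiting resolvent

Let $\sigma_1\le\sigma_2\le\cdots$ be the singular values of a complex Ginibre matrix with entries of variance $1/N$. The sequence $(N\sigma_k)$ converges, in the sense of finite dimensional distributions, to a sequence $0<d_1<d_2<\cdots$. Here $(4d_k^2)$ is the Bessel point process with parameter zero [11]. Let $D=\operatorname{diag}(d_k)$, and let $\Gamma$ be an independent infinite array of i.i.d. standard complex Gaussians.

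For an invertible diagonal matrix $\Delta$ and a matrix $K$ of the same finite size, put

$$\mathcal P(\Delta,K)=\Big(\frac{\det(\Delta-K)}{\det\Delta},\ \frac{\operatorname{adj}(\Delta-K)}{\det \Delta}\Big)\in\mathbf C\oplus \mathrm{HS}(\ell^2).$$

**Theorem 2.4** (The Ginibre pencil). *As $k\to\infty$, $\mathcal P(D_{[k]},w\Gamma_{[k]})$ converges in probability, locally uniformly in $w\in\mathbf C$, to a pair of entire functions $(\Xi(w),\mathsf A(w))$. The zeros of $\Xi$ form the infinite Ginibre point process of intensity $1/\pi$.*

We label the zeros so that $|w_1|<|w_2|<\cdots$. We define $\mathsf G=\mathsf A/\Xi$, which plays the role of $(D-w\Gamma)^{-1}$, and $\mathsf P_i=-\operatorname{Res}_{w_i}\mathsf G$.

### 2.2. Universality

Let $s_j(\cdot)$ denote the $j$-th largest singular value.

**Theorem 2.5** (Bulk universality of eigenvalues and overlaps). *Let $X$ satisfy Assumption 2.1 and let $z$ be in the bulk. Take any sequence $\eta_N\to0$ with $\eta_N\ge N^{-1/2}$, and set $v=m_{X-z}(\eta_N)$ and $q=q_{X-z}(\eta_N)$. Then $c\le v,q\le C$ w.h.p.*

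*Label the eigenvalues by increasing distance from $z$. For each fixed $i$, the eigenvalue $\mu_i$ is simple w.h.p. Moreover,*

$$\sqrt{Nq}\,(\mu_i-z)\to w_i,\qquad \frac{q}{Nv^2}\,\mathcal O_{ij}\to\operatorname{Tr}\mathsf P_j^*\mathsf P_i, \tag{2.1}$$

$$\frac1{Nv}\,s_j\Big(\big(X-z-w/\sqrt{Nq}\big)^{-1}\Big)\to s_j(\mathsf G(w)), \tag{2.2}$$

*jointly in distribution for any finite collection of indices $i,j$ and points $w\in\mathbf C$.*

The Ginibre ensemble is the case $b=0$, $Z_0=0$, $T=1$. So these are the Ginibre limits. In particular, the eigenvalue condition numbers $\sqrt{\mathcal O_{ii}}$ are exactly of order $\sqrt N$, as they are in [3, 12].

### 2.3. Polynomial matrix models

Let $r$ be fixed, and let $\mathsf V$ be a self-adjoint noncommutative polynomial in $X_1,\dots,X_r$ and their adjoints.

**Assumption 2.6.** The tuple $(X_1,\dots,X_r)$ has a probability density proportional to $e^{-N\operatorname{Tr}\mathsf V}$. There is $R_0$ such that $\limsup_N\mathbf E\|X_j\|^k\le R_0^k$ for all $j$ and $k$. The normalised trace of every word in the $X_j,X_j^*$ converges in probability to a constant.

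Thus we only ask that the model has a bounded large $N$ limit. See [14, 15] for classes of potentials where this is known.

**Theorem 2.7** (Matrix models). *Under Assumption 2.6, the empirical eigenvalue distribution of $X=X_1$ converges weakly in probability to a probability measure with a bounded density $\rho$. There is an open set $\mathcal D$ with $\int_{\mathcal D}\rho=1$ on which $\rho$ is smooth and positive. There is also a smooth function $v:\mathcal D\to(0,\infty)$ such that (2.1) and (2.2) hold at every $z\in\mathcal D$, with $q=\pi\rho(z)$ and $v=v(z)$.*

**Remark 2.8.** Our results concern complex matrices with a density, and we do not track rates. In the full generality of Assumption 2.1 we do not prove that the bulk contains almost all eigenvalues.

In Section 3 we prove the theorems, assuming the local law in Proposition 3.1 and the free probability statement in Lemma A.1. These are proved in Section 4 and Appendix A.

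## 3. Proof of the main results

Fix the parameters

$$s_*=N^{-0.7},\qquad t_*=T-s_*,\qquad \hat\eta=N^{-0.98},\qquad n=\lfloor N^{0.02}\rfloor,\qquad n'=\lfloor N^{0.2}\rfloor .$$

Let $\mathcal F_t$ be generated by $Z_0$ and $(W_u)_{u\le t}$. Define

$$A=\mathbf E[X\mid\mathcal F_{t_*}]-z,\qquad Y=A+W^1_T-W^1_{t_*}. \tag{3.1}$$

For a matrix $B$ we complement (1.1) by

$$\Theta^B=\eta\tilde R^{1/2}BR^{1/2},\qquad q^B_Y(\eta)=\langle|\Theta^B|^2\rangle,\qquad p^B_Y(\eta)=\langle|\Theta^B|^4\rangle. \tag{3.2}$$

We omit the superscript when $B=1$, which agrees with (1.1).

**Proposition 3.1** (Local law). *In the setting of Theorem 2.5 there are $\mathcal F_{t_*}$-measurable random variables $\hat v,\hat q$, not depending on the sequence $\eta_N$, such that the following hold w.h.p.*

*(a) $\|X-z-Y\|\le CN^{-1.05}$ and $c\le\hat v,\hat q\le C$.*

*(b) $m_Y(\eta)=\hat v+o(1)$ and $q_Y(\eta)=\hat q+o(1)$ uniformly in $\eta\in[N^{-0.99},\eta_N]$. Moreover, $v=\hat v+o(1)$ and $q=\hat q+o(1)$.*

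*(c) $q_{Y-\zeta}(\hat\eta)\le C$ and $p_{Y-\zeta}(\hat\eta)\le C/\hat\eta$ for all $|\zeta|\le N^{-1/3}$.*

*(d) $q_Y^A(\hat\eta)\le Cs_*$.*

### 3.1. Resampling the small singular values and vectors

Write $Y=U\Sigma V^*$, with singular values $\sigma_1\le\dots\le\sigma_N$ and singular vectors $\boldsymbol u_k,\boldsymbol v_k$. We choose the common phase of each pair $(\boldsymbol u_k,\boldsymbol v_k)$ uniformly at random. Set $d_k^N=N\hat v\sigma_k$.

We first claim that w.h.p.

$$d_k^N=(1+o(1))\,\pi k/2\qquad\text{uniformly in } n\le k\le n'. \tag{3.3}$$

Take any sequence $k=k_N$ in this range, and let $\nu_N=k^{-1}\sum_j\delta_{d_j^N/k}$. By (b), for every fixed $y>0$,

$$\int\frac{y}{x^2+y^2}\,\nu_N(\mathrm dx)=\frac1{\hat v}\,m_Y\Big(\frac{ky}{N\hat v}\Big)\to1 .$$

By the continuity theorem for Stieltjes transforms, $\nu_N$ converges vaguely to $\frac2\pi\mathrm dx$ on $[0,\infty)$. This proves (3.3).

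Let $\mathcal G$ be generated by $\mathcal F_{t_*}$ and $(\sigma_k,\boldsymbol u_k,\boldsymbol v_k)_{k>n}$. Choose $\mathcal G$-measurable unitaries $U_0,V_0$ having these vectors as their last $N-n$ columns. Then

$$U=U_0(\Omega_1\oplus1),\qquad V=V_0(\Omega_2\oplus1),\qquad \Omega_1,\Omega_2\in \mathrm U(n).$$

In block notation, the indices $1$ and $2$ refer to $k\le n$ and $k>n$, respectively.

For an increasing positive sequence $y=(y_k)_{n<k\le n'}$, let $\mu_y$ be the probability measure on $(0,\infty)^n$ with density proportional to

$$F(x,y)=\prod_{i<j\le n}(x_j-x_i)_+^2\prod_{j\le n<k\le n'}(y_k-x_j)_+^2 .$$

**Lemma 3.2** (Resampling). *W.h.p. the conditional law of $\big(\Omega_1,\Omega_2,((d_k^N)^2)_{k\le n}\big)$ given $\mathcal G$ is within $o(1)$ in total variation of $\mathrm{Haar}\otimes\mathrm{Haar}\otimes\mu_y$, where $y_k=(d_k^N)^2$.*

*Proof.* Given $\mathcal F_{t_*}$, the density of $Y$ is proportional to $\exp(-N\|Y-A\|_2^2/s_*)$. In the variables $\sigma_k^2$, the Jacobian of the singular value decomposition is $\prod_{i<j}(\sigma_i^2-\sigma_j^2)^2$. Hence the conditional law has a density with respect to the asserted product measure, proportional to

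$$\exp\Big(\frac N{s_*}\big[2\operatorname{Re}\operatorname{Tr}A_{11}^*\Omega_1\Sigma_1\Omega_2^*-\|\Sigma_1\|_2^2\big]\Big)\prod_{j\le n,\ k>n'}\Big(1-\frac{\sigma_j^2}{\sigma_k^2}\Big)^2, \tag{3.4}$$

where $A_{11}=(U_0^*AV_0)_{11}$.

By (3.3), (d) and (b), the following $\mathcal G$-measurable bounds hold w.h.p.:

$$\sigma_{n+1}\le \frac{Cn}N,\qquad \|A_{11}\|_2^2\le \frac{Cn^2s_*}{N},\qquad \sum_{k>n'}\sigma_k^{-2}\le \frac{CN^2}{n'} .$$

For the second bound we used $\|A_{11}\|_2^2\le CN\hat\eta^2q_Y^A(\hat\eta)$. For the third we used that the sum is at most $2Nm_Y(\sigma_{n'})/\sigma_{n'}$.

On this event, the exponent in (3.4) is uniformly $O(n^{5/2}(Ns_*)^{-1/2})=O(N^{-0.1})$, and the product is uniformly $1-O(n^3/n')=1-o(1)$. $\square$

Until the end of Section 3.3 we replace the conditional law by this product measure. This affects neither convergence in distribution nor statements that hold w.h.p.

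**Lemma 3.3** (Hard edge). *For fixed $k$, the conditional law of $(d_1^N,\dots,d_k^N)$ given $\mathcal G$ converges in probability to the law of $(d_1,\dots,d_k)$. The variables $\max_{k\le n}k^{3/4}/d_k^N$ are tight, and $\sup_kk^{3/4}/d_k<\infty$ almost surely.*

*Proof.* Since $u\mapsto u_+^2$ is log-concave, we have

$$F(x,y)F(x',y')\le F(x\wedge x',y)\,F(x\vee x',y')\qquad\text{for } y\le y',$$

in the coordinatewise order. The Holley–Preston inequality [19] states that this condition implies the stochastic domination $\mu_y\preceq\mu_{y'}$. Also, $\mu_{\lambda y}$ is the image of $\mu_y$ under multiplication by $\lambda$.

Let $x^0$ have the law $\mu_{y^0}$, where $y^0_k=(\pi k/2)^2$. By (3.3), w.h.p. we have, conditionally on $\mathcal G$,

$$(1-o(1))\,x^0\preceq\big((d_k^N)^2\big)_{k\le n}\preceq(1+o(1))\,x^0. \tag{3.5}$$

The law of $x^0$ does not depend on the model. So by (3.5) it suffices to prove the unconditional statements for one model. We take a Ginibre matrix $G$ at $z=0$. There $Y=G$, and $\hat v,\hat q\to1$ by (b) with a slowly decaying $\eta_N$ and the global laws. The convergence is then the definition of $(d_k)$.

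For tightness, let $G'$ be $G$ with $k$ rows removed. Interlacing and the mean of the inverse Wishart law give

$$\mathbf E\sum_{j>k}(N\sigma_j)^{-2}\le N^{-2}\,\mathbf E\operatorname{Tr}(G'G'^*)^{-1}\le 1/k .$$

Thus $\mathbf E(N\sigma_{2k})^{-2}\le k^{-2}$, and $\sum_{j\ge1}2^{3j/2}(N\sigma_{2^j})^{-2}$ has bounded expectation. Together with $d_1>0$, this proves the last two claims. $\square$

### 3.2. Reduction to a small pencil

Let $Q=U^*V$. Whenever the inverse exists, put

$$H(\zeta)=(\Sigma_2-\zeta Q_{22})^{-1},\qquad K(\zeta)=\zeta Q_{11}+\zeta^2Q_{12}H(\zeta)Q_{21}.$$

We use the rescaled quantities

$$w=\sqrt{N\hat q}\,\zeta,\qquad D^N=N\hat v\Sigma_1,\qquad \mathsf K(w)=N\hat vK(\zeta),\qquad g=\mathsf K'(0)=\hat v\sqrt{N/\hat q}\;Q_{11}.$$

Note that $\mathsf K(w)=\Omega_1^*\mathsf K_0(w)\Omega_2$ with a $\mathcal G$-measurable function $\mathsf K_0$.

**Lemma 3.4** (Reduction). *W.h.p. $H$ exists for $|w|\le cn^{1/8}$, and on this disk*

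$$\|\mathsf K(w)\|_2\le Cn|w|,\qquad \|\mathsf K(w)-wg\|_2\le Cn^{7/8}|w|^2,\qquad \|g\|\le Cn^{3/4}. \tag{3.6}$$

*On the same disk, $Y-\zeta$ is invertible exactly when $D^N-\mathsf K(w)$ is, and $\det(Y-\zeta)$ and $\det(D^N-\mathsf K(w))$ have the same zeros with multiplicity. Away from these zeros,*

$$\Big\|\frac{V^*(Y-\zeta)^{-1}U}{N\hat v}-(D^N-\mathsf K(w))^{-1}\Big\|_2\le Cn^{-1/8}\big(1+\|(D^N-\mathsf K(w))^{-1}\|_2\big). \tag{3.7}$$

*Proof.* Put $\eta=\hat\eta$. Let $\Pi(\zeta)$ be the orthogonal projection onto the graph $\{(\eta x,(\Sigma-\zeta Q)x):x\in\mathbf C^N\}$.

For any matrix $Y$, the columns of $\binom{\eta}{Y}R^{1/2}$ and $\binom{-Y^*}{\eta}\tilde R^{1/2}$ are orthonormal bases of its graph and of the orthogonal complement. In these bases, the derivative of the projection in a direction $E$ has zero diagonal blocks, and its off-diagonal blocks are $\Theta^E$ and its adjoint.

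By (c), the matrix $\Theta$ of $Y-\zeta$ satisfies $\|\Theta\|_2\le CN^{1/2}$ and $\|\Theta\|\le(Np)^{1/4}\le CN^{1/2}n^{-1/4}$. Integrating along a segment, we obtain for $|\zeta|\le N^{-1/2}n^{1/8}$

$$\|\Pi(\zeta)-\Pi(0)\|\le Cn^{-1/8},\qquad \|\Pi(\zeta)-\Pi(0)\|_2\le C\sqrt N|\zeta|. \tag{3.8}$$

Suppose $y=(\Sigma-\zeta Q)x$. Projecting $(\eta x,y)$ onto the complement of the graph of $\Sigma$ gives

$$\eta(\Sigma^2+\eta^2)^{-1/2}(y-\Sigma x)=(\Sigma^2+\eta^2)^{-1/2}(-\Sigma\ \ \ \eta)\,\big(\Pi(\zeta)-\Pi(0)\big)\binom{\eta x}{y}.$$

By (3.3), $\Sigma_1\le C\eta$ and $\Sigma_2\ge c\eta$. Set $\iota=(\eta x_1,y_2)$ and $o=(y_1,\eta x_2)$. The last identity then becomes

$$o=M(0)\iota+E(\zeta)\binom{\iota}{o},\qquad M(0)=\operatorname{diag}(\Sigma_1/\eta,\ \eta\Sigma_2^{-1}),$$

where $\|M(0)\|\le C$ and $E(\zeta)$ obeys both bounds in (3.8). In particular $\iota=0$ forces $o=0$, so $H$ exists.

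Solving for $o$ gives $o=M(\zeta)\iota$, where $M(\zeta)-M(0)$ again obeys both bounds in (3.8). On the other hand, block elimination gives

$$M(\zeta)=\begin{pmatrix}(\Sigma_1-K)/\eta&-\zeta Q_{12}H\\ \zeta HQ_{21}&\eta H\end{pmatrix}.$$

The upper left block yields $\|\mathsf K(w)\|_2\le Cn|w|$ and $\|\mathsf K(w)\|\le Cn^{7/8}$. The rest of (3.6) follows from Cauchy's estimates.

The off-diagonal blocks have norm at most $Cn^{-1/8}$. Since $\|\Sigma_2^{-1}\|_2^2\le CNm_Y(\eta)/\eta$, the lower right block gives $\|H\|_2\le CNn^{-1/2}$. The remaining claims follow from the Schur complement formulas for the determinant and for the inverse,

$$(\Sigma-\zeta Q)^{-1}=\binom{1}{\zeta HQ_{21}}(\Sigma_1-K)^{-1}\,(1\ \ \ \zeta Q_{12}H)+0\oplus H .\qquad\square$$

### 3.3. Convergence of the pencil

**Lemma 3.5** (Gaussian corner). *For fixed $k$, the pair $(D^N_{[k]},\mathsf K(w)_{[k]})$ converges in distribution to $(D_{[k]},w\Gamma_{[k]})$, locally uniformly in $w$.*

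*Proof.* We first show that $\|g\|_2/n\to1$ in probability. Let $\eta'=N^{-0.99}$ and $\delta=\eta'/\hat\eta\to0$. Put

$$\alpha_k=\frac{\eta'}{\sigma_k^2+\eta'^2},\qquad \beta_k=\frac{\hat\eta}{\sigma_k^2+\hat\eta^2}.$$

By (b),

$$\sum_{k,l}\alpha_k\alpha_l|Q_{kl}|^2=N(\hat q+o(1)),\qquad \sum_{k,l}\beta_k\beta_l|Q_{kl}|^2\le CN. \tag{3.9}$$

For $k>n$ we have $\alpha_k\le C\delta\beta_k$. Therefore $\sum_{k\le n}\alpha_k=N(\hat v+o(1))$, and the terms with $k,l>n$ contribute $O(\delta^2N)$ to the first sum in (3.9).

Next consider the terms with $k\le n<l$. Averaging over $\Omega_1$ replaces $\alpha_k$ by $n^{-1}\sum_{j\le n}\alpha_j\le CN/n\le C\beta_k$. So these terms are $O(\delta N)$ in probability. The terms with $l\le n<k$ are treated in the same way.

For the terms with $k,l\le n$ we use the following fact. If $\alpha,B\ge0$ are $n\times n$ matrices and $\Omega$ is Haar, then $\operatorname{Tr}\alpha\Omega^*B\Omega$ has mean $\operatorname{Tr}\alpha\operatorname{Tr}B/n$ and variance at most $\operatorname{Tr}\alpha^2\operatorname{Tr}B^2/(n^2-1)$. For $\alpha=\operatorname{diag}(\alpha_k)_{k\le n}$, the relative variance is at most $C/(N\eta')\to0$. Applying this to $\Omega_1$ and then to $\Omega_2$, we see that these terms sum to

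$$(1+o(1))\,N^2\hat v^2\|Q_{11}\|_2^2/n^2=(1+o(1))\,N\hat q\,\|g\|_2^2/n^2 .$$

Comparison with (3.9) gives $\|g\|_2/n\to1$.

Now represent the first $k$ columns of $\Omega_i$ as $\mathcal Z_i(\mathcal Z_i^*\mathcal Z_i)^{-1/2}$, with independent standard Gaussian $n\times k$ matrices $\mathcal Z_1,\mathcal Z_2$. We have $\mathcal Z_i^*\mathcal Z_i/n\to1$. So, given $\mathcal G$, the corner $g_{[k]}$ is asymptotically distributed as

$$\sum_j \frac{s_j(g)}n\,\boldsymbol z_j\boldsymbol z_j'^*,$$

with independent standard Gaussian vectors $\boldsymbol z_j,\boldsymbol z_j'\in\mathbf C^k$. The squares of the coefficients sum to $1+o(1)$, and the largest coefficient tends to zero by (3.6). The central limit theorem gives the limit $\Gamma_{[k]}$.

Finally, by (3.6),

$$\mathbf E\big[\|(\mathsf K(w)-wg)_{[k]}\|_2^2\,\big|\,\mathcal G\big]=k^2n^{-2}\|\mathsf K(w)-wg\|_2^2\to0,$$

and Cauchy's formula makes this convergence locally uniform. We conclude by Lemma 3.3 and conditional independence. $\square$

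**Lemma 3.6** (Truncation). *Let $\Delta=\operatorname{diag}(\delta_1,\dots,\delta_n)$ with $\delta_i\ge i^{3/4}/C_1$. Let $K$ be either $w\Gamma_{[n]}$ with $|w|\le C_1$, or $\Omega_1^*K_0\Omega_2$ with $\|K_0\|_2\le C_1n$ and independent Haar unitaries. Then for all $1\le k\le n$,*

$$\mathbf E\,\|\mathcal P(\Delta,K)-\mathcal P(\Delta_{[k]},K_{[k]})\|^2\le Ck^{-1/2},$$

*where $C$ depends only on $C_1$.*

*Proof.* Every $l\times l$ minor of $K$ has second moment at most $C^ll!$. In the Gaussian case this is immediate. In the Haar case, all $\binom nl^2$ minors have the same second moment, and their squared moduli sum to at most $\|K_0\|_2^{2l}/l!$. Minors with different sets of rows are orthogonal, by invariance under diagonal phases.

Write $\delta_S=\prod_{i\in S}\delta_i$. Expansion in the diagonal entries gives

$$\frac{\det(\Delta-K)}{\det\Delta}=\sum_S\frac{\pm\det K_{S,S}}{\delta_S},\qquad \frac{\operatorname{adj}(\Delta-K)_{aa}}{\det\Delta}=\sum_{S\not\ni a}\frac{\pm\det K_{S,S}}{\delta_{S\cup\{a\}}},$$

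$$\frac{\operatorname{adj}(\Delta-K)_{ab}}{\det\Delta}=\sum_{S\not\ni a,b}\frac{\pm\det K_{S\cup\{a\},S\cup\{b\}}}{\delta_{S\cup\{a,b\}}}\qquad(a\ne b).$$

A given denominator $\delta_I$ occurs at most $1+|I|^2$ times in total, always with a minor of size at most $|I|$. The terms with $I\subset\{1,\dots,k\}$ make up $\mathcal P(\Delta_{[k]},K_{[k]})$.

Let $e_l$ be the $l$-th elementary symmetric function of $(i^{-3/2})_{i\ge1}$. By orthogonality, the expectation is at most

$$\sum_{l\ge1}C^l\,l!\;e_{l-1}\sum_{i>k}i^{-3/2}.$$

For $x>0$ we have $e_l\le x^{-l}\prod_i(1+xi^{-3/2})\le x^{-l}e^{Cx^{2/3}}$. The choice $x=l^{3/2}$ gives $e_l\le C^ll^{-3l/2}$, so the sum over $l$ converges. $\square$

### 3.4. Proof of Theorems 2.4 and 2.5

Cauchy's formula upgrades Lemma 3.6 to a bound on the supremum over $w$ in any fixed disk. Its hypotheses hold with probability close to one when $C_1$ is large, by Lemma 3.3 and (3.6).

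The Gaussian case of the lemma shows that $\mathcal P(D_{[k]},w\Gamma_{[k]})$ is a Cauchy sequence in probability. This constructs $(\Xi,\mathsf A)$, and $\Xi(0)=1$. The Haar case, combined with Lemma 3.5, shows that

$$\mathcal P(D^N,\mathsf K(w))\to(\Xi(w),\mathsf A(w))$$

in distribution, locally uniformly in $w$. By Skorokhod's theorem we may assume that this convergence is almost sure.

By Lemma 3.4 and Hurwitz's theorem, the rescaled eigenvalues of $Y$ converge to the zeros of $\Xi$, with multiplicity. On compact sets free of these zeros, (3.7) gives

$$\frac1{N\hat v}\,V^*(Y-\zeta)^{-1}U\to\mathsf G(w) \tag{3.10}$$

uniformly in the Hilbert–Schmidt norm.

By (a), the matrix $E=X-z-Y$ satisfies $N\|E\|\to0$. On the same compact sets, the Neumann series therefore shows that $Y+\theta E-\zeta$ is invertible for all $\theta\in[0,1]$, and that (3.10) also holds with $X-z$ in place of $Y$. No eigenvalue crosses such a set during this homotopy. Hence the rescaled eigenvalues of $X-z$ also converge to the zeros of $\Xi$.

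Applied to the Ginibre ensemble at $z=0$, this identifies the zeros as the Ginibre point process and completes the proof of Theorem 2.4. In particular, the zeros are almost surely simple and have distinct moduli.

Integrating (3.10) for $X-z$ over a small circle around $w_i$ gives

$$\hat v^{-1}\sqrt{\hat q/N}\;V^*P_iU\to\mathsf P_i$$

in the Hilbert–Schmidt norm. Together with (3.10) and (b), this proves (2.1) and (2.2). $\square$

### 3.5. Proof of Theorem 2.7

*Step 1: the dynamics.* Let $\mathcal V=\operatorname{Tr}\mathsf V$. The diffusion with drift $-\frac14\nabla\mathcal V$ is reversible for the law of the model. It does not explode, because this measure is finite. We start it in equilibrium.

Let $\phi$ be a smooth compactly supported real function with $\phi(x)=x$ for $|x|\le R_0+2$. Modify the drift by first applying $\phi$ to the Hermitian real and imaginary parts of each matrix. The modified drift is bounded in operator norm and Lipschitz for $\|\cdot\|_2$, uniformly in $N$.

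For a small fixed $T$, the modified solution w.h.p. stays in the region where all norms are below $R_0+2$. There it coincides with the original solution. So $X$ agrees w.h.p. with a matrix satisfying Assumption 2.1.

*Step 2: the eigenvalue distribution.* Let $\mathsf x$ be the limit of $X$ in $*$-distribution, in a von Neumann algebra with trace $\tau$. Put $\mathcal U(z,\eta)=\tau\log(|\mathsf x-z|^2+\eta^2)$.

For $Y=X-z$ we have the identity $\sum_{ab}\partial_{X_{ab}}(YR)_{ab}=N^2m_Y^2$. Integration by parts and the Cauchy–Schwarz inequality give

$$\mathbf E\,m_Y^2\le C(\mathbf E\langle R\rangle)^{1/2}=C(\mathbf E\,m_Y/\eta)^{1/2}.$$

Thus $\mathbf E\,m_Y(\eta)\le C\eta^{-1/3}$. Since $\partial_\eta\langle\log(Y^*Y+\eta^2)\rangle=2m_Y$, it follows that

$$\mathbf E\big|\langle\log(Y^*Y+\eta^2)\rangle-\langle\log Y^*Y\rangle\big|\le C\eta^{2/3},$$

uniformly in $z$ and large $N$. By Girko's formula, the eigenvalue distribution converges to the Brown measure $\frac1\pi\partial_z\partial_{\bar z}\mathcal U(z,0)$.

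*Step 3: the bulk.* By integration by parts, the limits of $\sqrt2\operatorname{Re}X_j$ and $\sqrt2\operatorname{Im}X_j$ satisfy the Schwinger–Dyson equations (A.1), with $\xi_i$ the cyclic derivatives of $\mathsf V$. By Lemma A.1 we may write $\mathsf x=\mathsf a+\sqrt s\,\mathsf c$, where $s>0$ and $\mathsf c$ is a standard circular element free from $\mathsf a$.

We use two known facts about such sums [2, 28]. First, the Brown measure has a density $\rho\le1/(\pi s)$. Second, let $R_\omega=(|\mathsf a-z|^2+\omega^2)^{-1}$, and let $\omega=\omega(z,\eta)>0$ solve $\omega(1-s\tau(R_\omega))=\eta$. Then

$$\tfrac12\partial_\eta\mathcal U=\omega\,\tau(R_\omega),\qquad -\partial_z\mathcal U=\tau\big(R_\omega(\mathsf a-z)^*\big). \tag{3.11}$$

Define the open set $\mathcal D=\{z:\tau(|\mathsf a-z|^{-2})>1/s\}$. On $\mathcal D$ the equation for $\omega$ has a positive solution also at $\eta=0$. There the $\omega$-derivative of its left side is $2s\omega^2\tau(R_\omega^2)>0$. So $\omega$ and $\mathcal U$ are smooth on $\mathcal D\times[0,1]$.

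Letting first $N\to\infty$ and then $\eta\to0$, we find for $z\in\mathcal D$

$$m_{X-z}(\eta)\to v(z):=\omega(z,0)/s>0,\qquad q_{X-z}(\eta)\to\pi\rho(z).$$

Hence $z$ is in the bulk. Theorem 2.5 with a slowly decaying $\eta_N$ gives $\rho(z)>0$ and the asserted convergence.

*Step 4: the complement has no mass.* If $z\notin\mathcal D$, then $\omega(z,\eta)\to0$ as $\eta\to0$, and $(\mathsf a-z)^{-1}$ has norm at most $s^{-1/2}$ in $L^2(\tau)$. The second expression in (3.11) is always bounded by $s^{-1/2}$. So the Cauchy transform $\gamma=-\partial_z\mathcal U(\cdot,0)$ equals $\tau((\mathsf a-z)^{-1})$ almost everywhere on $\mathcal D^c$.

For two such points $z,z'$ we have

$$\frac{\gamma(z')-\gamma(z)}{z'-z}=\tau\big((\mathsf a-z')^{-1}(\mathsf a-z)^{-1}\big).$$

As $z'\to z$ within $\mathcal D^c$, the operators $(\mathsf a-z')^{-1}$ stay bounded in $L^2(\tau)$ and converge in $L^1(\tau)$. They therefore converge weakly in $L^2(\tau)$, and the difference quotient has a limit.

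Since $\rho$ is bounded, $\gamma$ is locally in $W^{1,p}$ for every finite $p$, and so it is differentiable almost everywhere. At almost every density point of $\mathcal D^c$ we conclude that $\pi\rho=-\partial_{\bar z}\gamma=0$. $\square$

## 4. Local law: proof of Proposition 3.1

Throughout this section $s=T-t$ is the remaining time, and $s\le\min(T,1/L)$.

### 4.1. The martingale

Let $M_t=\mathbf E[X\mid\mathcal F_t]$, and let $\pi_1$ be the projection onto the first component. Let $\mathcal J_{t,T}$ be the Jacobian of the stochastic flow from time $t$ to time $T$. Gronwall's inequality gives $\|\mathcal J_{t,T}-1\|\le e^{Ls}-1$. By the Clark–Ocone formula [21], applied conditionally on $Z_0$,

$$\mathrm dM_t=J_t\,\mathrm dW_t,\qquad J_t=\mathbf E[\pi_1\mathcal J_{t,T}\mid\mathcal F_t].$$

In particular,

$$\|J_t-\pi_1\|\le2Ls,\qquad \|J_tJ_t^t-1\|\le8Ls. \tag{4.1}$$

Put $X^s=M_{T-s}+W_T^1-W^1_{T-s}$. For unit vectors $\boldsymbol x,\boldsymbol y$, the quantity $\operatorname{Re}\langle \boldsymbol x,(X-X^s)\boldsymbol y\rangle$ is a stochastic integral with quadratic variation at most $L^2s^3/N$. The Gaussian tail bound and a net of the sphere give

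$$\|X-X^s\|\le CLs^{3/2} \tag{4.2}$$

with probability at least $1-e^{-N}$, where $C$ is absolute. For $s=s_*$ this is the first claim in (a).

Define $Y_t=M_t-z$ for $t\le t_*$, and $Y_t=A+W^1_t-W^1_{t_*}$ for $t\ge t_*$. Then $Y_T=Y$, and the martingale $Y_t$ also obeys (4.1).

### 4.2. Basic control quantities

Fix a matrix $B\neq0$ and drop it from the notation (3.2). We consider $m$, $m'=\partial_\eta m$, $q$, $p$ and

$$f=\eta\langle B^*\tilde RYR\rangle$$

as functions of $(Y,\eta)$. Let

$$\mathcal L=\mathcal L_0-m\,\partial_\eta,\qquad \mathcal L_0=\frac1N\sum_{ab}\partial_{Y_{ab}}\partial_{\bar Y_{ab}} .$$

**Lemma 4.1** (Drifts). *We have*

$$\mathcal Lm=0,\qquad \mathcal Lm'=m'^2,\qquad \mathcal Lf=m'f,\qquad \mathcal Lq=2|f|^2,\qquad |\mathcal Lp|\le C\Big(\frac{q^2}{\eta^2}+\frac{p|f|^2}q\Big).$$

*Proof.* Let $\mathcal U=\langle\log(Y^*Y+\eta^2)\rangle$. Direct differentiation gives $\partial_\eta\mathcal U=2m$ and $\mathcal L_0\mathcal U=m^2$. Let $\partial,\bar\partial$ be the Wirtinger derivatives in the direction $B$. Then $\bar\partial m=-f$ and $\partial\bar\partial\,\mathcal U=q$. The four identities follow by applying $\partial_\eta$, $\partial_\eta^2$, $\partial_\eta\bar\partial$ and $\partial\bar\partial$ to $\mathcal L_0\mathcal U=m^2$.

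For $p=\langle(B^*\,\eta\tilde R\,B\,\eta R)^2\rangle$ we use the resolvent

$$G=\begin{pmatrix}-\mathrm i\eta&Y\\Y^*&-\mathrm i\eta\end{pmatrix}^{-1}.$$

Its diagonal blocks are $\mathrm i\eta\tilde R$ and $\mathrm i\eta R$. It satisfies $\mathcal L_0G=\mathrm imG^2=m\,\partial_\eta G$, that is, $\mathcal LG=0$. So $\mathcal Lp$ contains only terms in which two different resolvents are differentiated. For these we use

$$\mathrm dR=-R(Y^*\mathrm dY+\mathrm dY^*Y)R,\qquad \mathrm d\tilde R=-\tilde R(\mathrm dY\,Y^*+Y\mathrm dY^*)\tilde R,$$

and the contraction rule that turns $\langle K_1\mathrm dY K_2\mathrm dY^*\rangle$ into $\langle K_1\rangle\langle K_2\rangle$.

The two factors $R$ produce $\eta^2\langle RFR\rangle\langle YRFRY^*\rangle$, where $F=\eta B^*\tilde RB$. Since $\langle FR\rangle=q/\eta$, this is at most $q^2/\eta^2$. The same bound holds for the two factors $\tilde R$.

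One factor $R$ and one factor $\tilde R$ produce $\bar f\,\langle\Theta^*\Theta\Theta^*\tilde R^{1/2}YR^{1/2}\rangle$ or its complex conjugate. This is at most $|f|\sqrt{qp}/\eta\le q^2/\eta^2+p|f|^2/q$ in modulus. $\square$

The next lemma controls the part of the covariance that is not isotropic. We write $\|\nabla^2\Psi\|_{\rm tr}$ for the trace norm of the real Hessian in $Y$. Real and imaginary parts of $\Psi$ are treated separately.

**Lemma 4.2** (Derivatives). *Let $(\Psi,\Psi^\natural)$ be one of the pairs*

$$(m,m),\qquad (m',\,m/\eta),\qquad (f,\sqrt{qm/\eta}\,),\qquad (q,q),\qquad (p,p).$$

*Then $|\Psi|\le\Psi^\natural$ and, with an absolute constant $C$,*

$$|\partial_\eta\Psi|\le \frac{C\Psi^\natural}\eta,\qquad |D\Psi[E]|\le\frac{C\Psi^\natural}\eta\|E\|,\qquad \|\nabla^2\Psi\|_{\rm tr}\le \frac{CN(\eta m)^{1/4}}{\eta^2}\,\Psi^\natural .$$

*Proof.* The matrices $\chi=\eta R^{1/2}$, $\tilde\chi=\eta\tilde R^{1/2}$ and $S=YR^{1/2}$ are contractions, and $\langle\chi^2\rangle=\langle\tilde\chi^2\rangle=\eta m\le1$. We have

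$$\eta m=\langle\chi^2\rangle,\quad \eta^2m'=\langle\chi^2\rangle-2\langle\chi^4\rangle,\quad \eta f=\langle\Theta^*\tilde\chi S\rangle,\quad q=\langle\Theta^*\Theta\rangle,\quad p=\langle(\Theta^*\Theta)^2\rangle .$$

In each trace we *mark* $k$ factors. We mark two factors $\chi$ for $m$ and $m'$. We mark $\Theta^*$ and one factor $\tilde\chi$ or $\chi$ for $f$. We mark all factors for $q$ and $p$. Thus $k=2$ or $k=4$. Hölder's inequality, with the marked factors in the normalised Schatten $k$-norm, gives $|\Psi|\le\Psi^\natural$.

Put $P=S^*E\chi$. Using $SS^*=1-\tilde\chi^2$, we compute

$$\partial_\eta R=-\tfrac2\eta R^{1/2}\chi^2R^{1/2},\qquad DR[E]=-\tfrac1\eta R^{1/2}(P+P^*)R^{1/2},$$

$$D^2R[E,E]=\tfrac2{\eta^2}R^{1/2}\big(P^2+P^{*2}+PP^*-\chi E^*\tilde\chi^2E\chi\big)R^{1/2}. \tag{4.3}$$

Analogous formulas hold for $\tilde R$. Differentiating the explicit $Y$ in $f$ replaces $\tilde\chi S$ by $\tilde\chi E\chi/\eta$. So every derivative preserves the marked factors, and inserts only contractions, $1/\eta$, and $E$ or $E^*$. This proves the first two bounds.

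Each term of a second derivative has the form $\eta^{-2}\langle K_1E^\#K_2E^\#\rangle$, where each $E^\#$ is $E$ or $E^*$. The singular values of the map $E\mapsto K_1EK_2$ are the products of those of $K_1$ and $K_2$. Hence this quadratic form has trace norm at most $CN\eta^{-2}\langle|K_1|\rangle\langle|K_2|\rangle$.

We claim that the marks can be placed so that one of $K_1,K_2$ contains an unmarked $\chi$ or $\tilde\chi$ and fewer than $k$ marked factors. If both derivatives act on the same resolvent, take the piece between the two copies of $E$ in (4.3). Otherwise, each piece contains a marked factor, and the derivative of a resolvent supplies an additional $\chi$ or $\tilde\chi$.

Hölder's inequality then gains the factor $\langle\chi^k\rangle^{1/k}\le(\eta m)^{1/4}$. $\square$

### 4.3. The initial point

**Lemma 4.3.** *For every $c_0\in(0,1)$ there are a finite set $\mathcal S\subset(0,\min(T,1/L)]$ and a constant $C$ with the following property. W.h.p. there exist $s_0\in\mathcal S$ and $v_0\in[\kappa/2,C]$ such that $\langle |Y_{T-s_0}|^2\rangle\le C$ and the function $m=m_{Y_{T-s_0}}$ satisfies*

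$$\Big|\frac{m(s_0v_0)}{v_0}-1\Big|\le c_0,\qquad s_0\,m'(s_0v_0)\le\frac{14}{15},\qquad Ls_0^{1/4}v_0^{-3/2}\le c_0. \tag{4.4}$$

*Proof.* Fix $s$, independent of $N$, and write $m_0=m_{Y_{T-s}}$. The function $\omega\mapsto\omega-sm_0(\omega)=\omega(1-s\langle R(\omega)\rangle)$ is increasing where it is positive, and it takes every positive value. We claim that

$$m_{X^s-z}\big(\omega-sm_0(\omega)\big)=m_0(\omega)+o(1) \tag{4.5}$$

in probability, uniformly as long as the argument on the left stays in a compact subset of $(0,\infty)$.

To see this, add the Brownian increment gradually, and evaluate $m$ at $\omega-u\,m_0(\omega)$ at time $u\le s$. Since $\mathcal Lm=0$, the drift is $(m-m_0(\omega))m'$. The quadratic variation is $O(1/N)$. Gronwall's inequality and equicontinuity give (4.5).

Let $C_0=2/c_0$, and define $\gamma>0$ by $(20C_0)^\gamma=1.1$. Take a small $\eta_0$ such that $m_{X-z}(\eta_0)\ge\kappa$ w.h.p. Let $\eta_1$ maximise $\eta^{-\gamma}m_{X-z}(\eta)$ on $[\eta_0,\infty)$, and set $m_1=m_{X-z}(\eta_1)$. Using $m\le1/\eta$, we get

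$$\kappa\le m_1\le1/\eta_0,\qquad \eta_1^{1+\gamma}\le\eta_0^\gamma/\kappa,\qquad m_{X-z}\le1.1\,m_1\ \text{ on }[\eta_1,20C_0\eta_1].$$

In particular, $\eta_1$ is as small as we wish if $\eta_0$ is small.

Let $s$ be the integer power of two with $C_0\eta_1\le sm_1<2C_0\eta_1$. It lies in a finite deterministic set $\mathcal S$, and (4.2) and (4.5) hold w.h.p. for all elements of $\mathcal S$. Moreover,

$$Ls^{3/2}/\eta_1\le L(2C_0/\kappa)^{3/2}\eta_1^{1/2}$$

is small. By (4.2) and Lemma 4.2, the ratio $m_{X^s-z}(\eta)/m_{X-z}(\eta)$ therefore lies in $[0.95,1.05]$ for all $\eta\ge\eta_1$.

Define $\omega$ by $\omega-sm_0(\omega)=\eta_1$. By (4.5), $m_0(\omega)\in[0.9m_1,1.1m_1]$. Hence $0.9\,C_0\eta_1\le\omega\le5C_0\eta_1$.

The point $4\omega-sm_0(4\omega)$ lies in $[\eta_1,20C_0\eta_1]$. So (4.5) also gives $m_0(4\omega)\le 2m_0(\omega)$, which means $\langle R(4\omega)\rangle\le\frac12\langle R(\omega)\rangle$. By the resolvent identity, $\frac12\langle R(\omega)\rangle\le15\omega^2\langle R(\omega)^2\rangle$. Therefore

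$$s\,m_0'(\omega)=s\langle R\rangle-2s\omega^2\langle R^2\rangle\le\tfrac{14}{15}\,s\langle R\rangle\le\tfrac{14}{15}.$$

Set $s_0=s$ and $v_0=\omega/s$. Then $m_0(\omega)/v_0=1-\eta_1/\omega$, and (4.4) follows when $\eta_0$ is small. The bound on $\langle|Y_{T-s_0}|^2\rangle$ follows from Assumption 2.1 and (4.2). $\square$

### 4.4. The steered characteristic

Let $c_0$ be a small absolute constant, to be fixed below. Take the largest $s_0\in\mathcal S$ for which the conclusion of Lemma 4.3 holds, and then the smallest admissible $v_0$. The time $t_0=T-s_0$ is a stopping time with finitely many values. We condition on $\mathcal F_{t_0}$.

Fix a target $\eta_*\in[N^{-0.99},\eta_N]$ and a shift $|\zeta|\le N^{-1/3}$. We evaluate all control quantities at $(Y_t-\zeta,\eta_t)$, where

$$\eta_t=\eta_*+s\,y_t,\qquad \dot y_t=\frac{60\,(m-y_t)}{s},\qquad y_{t_0}=v_0 .$$

Then $\dot\eta_t=-m+61(m-y_t)$, and $\eta_t\to\eta_*$ as $t\to T$ if $y_t$ stays bounded. We use the logarithmic time $\ell=\log(s_0/s)$, for which $\mathrm dt=s\,\mathrm d\ell$, and the variables

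$$\varepsilon=\frac{m-y}{v_0},\qquad a=s\,m',\qquad h=f\sqrt{s/q}.$$

By (4.4), initially $|\varepsilon|\le c_0+o(1)$ and $a\le\frac{14}{15}+o(1)$.

We stop the process when $a$ reaches $\frac{29}{30}$, or when $m$ or $y$ leaves $[v_0/2,2v_0]$. Until then,

$$\eta_t\ge\eta_*+sv_0/2,\qquad sm/\eta_t\le4,\qquad |a|\le4,\qquad |h|\le2 .$$

*The equations.* Itô's formula and Lemma 4.1 give

$$\begin{aligned}
\mathrm d\varepsilon&=-(60-61a)\,\varepsilon\,\mathrm d\ell+\mathrm d\mathcal E,\\
\mathrm da&=-(1-a)\,a\,\mathrm d\ell+O(|\varepsilon|)\,\mathrm d\ell+\mathrm d\mathcal E,\\
\mathrm dh&=-(\tfrac12-a+|h|^2)\,h\,\mathrm d\ell+O(|\varepsilon|)\,\mathrm d\ell+\mathrm d\mathcal E,\\
\mathrm d\log q&=2|h|^2\,\mathrm d\ell+O(|\varepsilon|)\,\mathrm d\ell+\mathrm d\mathcal E,\\
\mathrm d\log(p+1/\eta_*)&=O\big(\eta_*q^2s/\eta_t^2+|h|^2+|\varepsilon|\big)\,\mathrm d\ell+\mathrm d\mathcal E .
\end{aligned} \tag{4.6}$$

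The terms $O(|\varepsilon|)$ come from $(\dot\eta_t+m)\partial_\eta$. The error process $\mathcal E$ is different in each line. By (4.1) and Lemma 4.2, it has three parts.

1. The difference $J_tJ_t^t-1$ contributes a drift of size at most $CLs^2\eta_t^{-2}(\eta_tm)^{1/4}\,\mathrm d\ell$. This is at most $CLs^{1/4}v_0^{-3/2}\,\mathrm d\ell\le Cc_0e^{-\ell/4}\,\mathrm d\ell$.
2. The second order terms in the chain rule contribute a drift of size at most $Cs(N\eta_t^2)^{-1}\mathrm d\ell$.
3. The martingale part has quadratic variation at most $Cs(N\eta_t^2)^{-1}\mathrm d\ell$.

All these constants are absolute. For large $N$ we have

$$\frac s{N\eta_t^2}\le\min\big(2v_0^{-1}N^{-0.01},\ sN\big)\le (s/N)^{0.002}.$$

Put $\theta=1/2000$. We apply the Gaussian tail bound for continuous martingales on each interval $[j,j+1]$ and sum over $j$. It follows that, outside an event of probability at most $e^{-N^{c}}$,

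$$\operatorname{osc}_{[j,j+1]}\mathcal E\le Cc_0e^{-\theta j}\qquad\text{for all integers } j\ge0. \tag{4.7}$$

*Stability.* We use an elementary fact. Suppose that $\mathrm dx=-\lambda x\,\mathrm d\ell+\mathrm d\mathcal E$, where $\mathcal E$ satisfies (4.7), $|\lambda|\le C$, and $\int_u^\ell\lambda\ge(\ell-u)/30-C$ for $u\le\ell$. Then

$$\Big|x(\ell)-e^{-\int_0^\ell\lambda}x(0)\Big|\le Cc_0\sum_{j\le \ell}e^{-(\ell-j)/30}e^{-\theta j}\le Cc_0e^{-\theta\ell}. \tag{4.8}$$

This follows from variation of constants and integration by parts on each unit interval.

Before the stopping time, $60-61a\ge1$ and $1-a\ge\frac1{30}$. The first line of (4.6) thus gives $|\varepsilon|\le Cc_0e^{-\theta\ell}$. Hence all terms $O(|\varepsilon|)\,\mathrm d\ell$ can be absorbed into $\mathcal E$.

The second line gives $a\le\frac{14}{15}+Cc_0$ and $|a|\le Ce^{-\theta\ell}$. Since $\mathrm dy=60v_0\varepsilon\,\mathrm d\ell$, both $y$ and $m$ stay within $Cc_0v_0$ of $v_0$. So if $c_0$ is small enough, the process is never stopped.

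Now $\int|a|\,\mathrm d\ell\le C$, so (4.8) applies to the third line and gives $|h|\le Ce^{-\theta\ell}$. With the fourth line, we obtain

$$|m_t-m_T|\le Cv_0e^{-\theta\ell},\qquad |\log q_t-\log q_T|\le Ce^{-\theta\ell}. \tag{4.9}$$

Here $m_t,q_t$ are the values along the trajectory. Thus $m_T=m_{Y-\zeta}(\eta_*)$ and $q_T=q^B_{Y-\zeta}(\eta_*)$.

### 4.5. Conclusion

From now on constants may depend on all fixed parameters. The bounds on $m_T,q_T,p_T$ below hold simultaneously for all $\eta_*$ and $\zeta$. This follows from a union bound over a net of polynomial size and Lemma 4.2.

*Proof of (c).* Take $B=1$. At time $t_0$ the parameter $\eta$ is of order one, so $q_{t_0},p_{t_0}\le C$. Two applications of the arithmetic–geometric mean inequality give

$$q_{t_0}\ge\eta^2\det(\tilde RR)^{1/N}\ge\eta^2\big(\langle|Y_{t_0}-\zeta|^2\rangle+\eta^2\big)^{-2}\ge c .$$

By (4.9), $c\le q_t\le C$ at all times. Also $\int\eta_*\eta_t^{-2}\,\mathrm dt\le2/v_0$. The last line of (4.6) therefore gives $p_T\le C/\eta_*$.

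*Proof of (a) and (b).* Let $\hat v,\hat q$ be the values of $m_t,q_t$ at $t=t_*$, along the trajectory with $B=1$, $\zeta=0$ and $\eta_*=N^{-0.99}$. Set both equal to one if they are undefined. They are $\mathcal F_{t_*}$-measurable and of order one, which completes (a). By (4.9), they differ by $o(1)$ from the terminal values of this trajectory.

Now compare with any other target $\eta_*\le\eta_N$. At a fixed $\ell$, the two solutions $y$ differ by at most $C(\ell)\eta_N$, by Gronwall's inequality. Hence so do the values of $m$ and $q$. By (4.9), the terminal values differ by at most $C(\ell)\eta_N+Ce^{-\theta\ell}$. Letting $N\to\infty$ and then $\ell\to\infty$ proves the first part of (b). The second part follows from Lemma 4.2, because $\|X-z-Y\|/\eta_N\to0$.

*Proof of (d).* Take $\eta_*=\hat\eta$ and $\zeta=0$. The matrix $B=A=Y_{t_*}$ is $\mathcal F_{t_*}$-measurable, and it is nonzero because $m_{t_*}\le C$. So we may run the third and fourth lines of (4.6) with this $B$, starting from time $t_*$. Since $|h|\le2$ at that time, the same argument gives $q^A_T\le Cq^A_{t_*}$. Finally, at time $t_*$,

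$$q^A=\eta^2\langle A^*\tilde RAR\rangle\le\eta^2\langle R\rangle=\eta m\le Cs_* .\qquad\square$$

## Appendix A. Polynomial models contain a free Gaussian component

We write $\partial_i$ for the free difference quotient and $\mathscr D_i$ for the cyclic derivative.

**Lemma A.1.** *Let $x=(x_1,\dots,x_d)$ be bounded self-adjoint elements of a tracial von Neumann algebra. Suppose that there are polynomials $\xi_i$ such that*

$$\tau\big(\xi_i(x)P(x)\big)=(\tau\otimes\tau)\big(\partial_iP(x)\big) \tag{A.1}$$

*for all polynomials $P$. Then, for every small $s>0$, the tuple $x$ has the law of $\mathsf a+\sqrt sS$. Here $\mathsf a$ is a bounded self-adjoint tuple and $S$ is a standard free semicircular family, free from $\mathsf a$.*

*Proof.* Take $S$ free from $x$. For $s\le1$ put $\epsilon=\mathrm i\sqrt s$, $\alpha=x+\epsilon S$ and $\tau_s(P)=\tau(P(\alpha))$. The functional $\tau_s$ is tracial. It is Hermitian because $S$ and $-S$ have the same law. Its free cumulants are those of $x$, except that the second ones are lowered by $s\delta_{ij}$. So it suffices to show that $\tau_s$ is the law of a bounded self-adjoint tuple.

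Let $r_0=2+\max_i\|x_i\|$. Let $\mathcal A_\varrho$ be the Banach algebra of noncommutative power series $\sum_wc_ww$ with the norm $\sum_w|c_w|\varrho^{|w|}$.

*Step 1: eliminating $S$.* By freeness, (A.1) extends to polynomials in $(x,S)$, with the derivative acting on $x_i$ only. The corresponding identity holds for $S_i$, with $S_i$ in place of $\xi_i(x)$; see [26]. For a polynomial $Q$ in the letters $(\alpha,S)$, the chain rule then gives

$$\tau(S_iQ)=(\tau\otimes\tau)(\partial_{S_i}Q)+\epsilon\,\tau(\xi_i(x)Q), \tag{A.2}$$

where $\partial_{S_i}$ is taken at fixed $\alpha$.

Define a linear map $\mathcal T$ on series in $(\alpha,S)$ as follows. It fixes the words that do not contain $S$. If the word $w$ does not contain $S$, then for any word $Q$ we set

$$\mathcal T(wS_iQ)=\sum_{Q=Q_1S_iQ_2}\tau(Q_1)\,wQ_2+\epsilon\,w\,\xi_i(\alpha-\epsilon S)\,Q .$$

By (A.2), $\tau((\mathcal TF)P(\alpha))=\tau(FP(\alpha))$ for all polynomials $F(\alpha,S)$ and $P(\alpha)$.

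In $\mathcal A_{4r_0}$, the map $\mathcal T$ multiplies the norm of a word containing $S$ by at most

$$(4r_0)^{-2}\sum_{k\ge0}4^{-k}+C\sqrt s\le\tfrac12$$

when $s$ is small. Hence $\mathcal T^k\xi_i(\alpha-\epsilon S)$ converges geometrically to a series $\xi_i^s$ in $\alpha$ alone. This series is bounded and continuous in $s$ as an element of $\mathcal A_{4r_0}$. It satisfies

$$\tau_s(\xi_i^sP)=\tau(\xi_i(x)P(\alpha)).$$

*Step 2: transport.* By (A.2) and Step 1,

$$\frac{\mathrm d}{\mathrm ds}\tau_s(P)=\frac\epsilon{2s}\sum_i\tau\big(S_i\,\mathscr D_iP(\alpha)\big)=-\frac12\sum_i\tau_s(\xi_i^s\,\mathscr D_iP). \tag{A.3}$$

Since $\tau_s$ is Hermitian and tracial, (A.3) remains true when each $\xi_i^s$ is replaced by its self-adjoint part. We make this replacement. By continuity, (A.3) extends to all $P\in\mathcal A_{2r_0}$.

Substitution into $\xi^s$ is bounded and analytic on the tuples in $\mathcal A_{2r_0}^d$ whose entries have norm less than $3r_0$. So for small $0\le u\le s$ the equation

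$$\partial_s\Phi_{u,s}=-\tfrac12\,\xi^s(\Phi_{u,s}),\qquad \Phi_{u,u}=\mathrm{id},$$

has a self-adjoint solution in $\mathcal A_{2r_0}^d$.

By the flow property, $\partial_u\Phi_{u,s}$ is the derivative of $\Phi_{u,s}$ in the direction $\frac12\xi^u$. Together with (A.3), this shows that $\tau_u(P\circ\Phi_{u,s})$ does not depend on $u$. Therefore $\tau_s(P)=\tau(P(\mathsf a))$, where $\mathsf a=\Phi_{0,s}(x)$ is a bounded self-adjoint tuple. $\square$
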